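\documentclass[a4paper,12pt]{amsart}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage{a4wide}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{remark}
\newtheorem{es}[teo]{Example}

\def\R{\mathbb R}
\def\eps{\varepsilon}
\def\DG{{\mathcal G}_k^\eps}
\def\HHH{{\mathrm H}}
\def\BBB{{\mathrm B}}
\def\VVV{{\mathrm V}}
\def\FF{{\mathcal F}}
\def\DD{{\mathcal D}}
\def\RR{{\mathcal R}}
\def\NN{{\mathcal N}}

\begin{document}

\title[De Giorgi's Approximation after a Collapse]
{De Giorgi's Approximation of Mean Curvature Flow after a Collapse}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
De Giorgi proposed to continue mean curvature flow past singularities as a limit of smooth flows of higher order. We identify this limit for two classes of flows which collapse onto a submanifold of positive dimension. The limit exists, but it is not a mean curvature flow: the collapsed submanifold moves by an explicit multiple, greater than one, of its mean curvature. The multiple depends on the order of the regularization and on how the collapse took place. This happens in every dimension $n\geq2$, in every codimension and for every admissible order, already for embedded mean convex tori.
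\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A compact submanifold of the Euclidean space that moves by mean curvature becomes singular in finite time. The flow can be continued in a weak sense, as a family of varifolds~\cite{brakke} or as a level set~\cite{ambson,cgg,es}. De~Giorgi~\cite{degiorgi} suggested another way, namely to approximate it by smooth flows of higher order. For an immersion $\varphi:M\to\R^{n+m}$ of a closed $n$--dimensional manifold and $\eps>0$, consider
\begin{equation*}
\DG(\varphi)=\int_M\bigl(1+\eps|A^k|^2\bigr)\,d\mu\,,\qquad
A^M(x)=\frac{|x|^2-[d^M(x)]^2}{2}\,,
\end{equation*}
where $d^M$ is the distance from (a small embedded piece of) $\varphi(M)$ and $A^k$ is the tensor of the $k$--th derivatives of $A^M$. If $k>[n/2]+2$, the gradient flow $\varphi^\eps$ of $\DG$ is smooth for all times, by a theorem of Eminenti and Mantegazza~\cite{emiman}. De~Giorgi asked whether these flows converge to the motion by mean curvature as $\eps\to0$ (see~\cite[p.~267]{degiorgi} and the end of~\cite{emiman}). Bellettini, Mantegazza and Novaga~\cite{bmn} proved that they do before the first singular time. They left open the problem of describing the limit afterwards, with the aim of obtaining a new notion of weak solution.

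We solve this problem for two classes of initial data, and the answer is not the expected one. In both classes the mean curvature flow collapses onto a submanifold of lower dimension, which we call the {\em core}. Throughout the paper
$$
n\geq2\,,\qquad k>[n/2]+2\,,\qquad q=2k-4\,.
$$

The first class consists of hypersurfaces. A {\em ring} is an embedding of $M=S^{n-1}\times S^1$ in $\R^n\times\R$ of the form
\begin{equation}\label{ring}
\varphi_0(\omega,\theta)=\bigl(\gamma_1(\theta)\omega,\gamma_2(\theta)\bigr)\,,\qquad\text{with $\gamma_1>0$ even and $\gamma_2$ odd.}
\end{equation}
The plane curve $\gamma=(\gamma_1,\gamma_2)$ is its {\em profile}. We say that the ring is {\em collapsing} if, along its mean curvature flow $\varphi:M\times[0,T)\to\R^{n+1}$, the profiles shrink to a point $(R_T,0)$ with $R_T>0$ and, suitably translated and dilated, converge smoothly to a circle. Every sufficiently thin round torus is a mean convex collapsing ring (Lemma~\ref{examples}).

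\begin{teo}\label{main1}
Let $\varphi_0$ be a collapsing ring and let
$$
\Lambda=\frac{2q}{q-1}=\frac{4k-8}{2k-5}\,.
$$
As $\eps\to0$, the flows $\varphi^\eps$ starting from $\varphi_0$ converge uniformly on $M\times[0,+\infty)$. The limit is $\varphi$ for $t<T$, and for $t\geq T$ it is
$$
(\omega,\theta,t)\mapsto\bigl(\widehat R(t)\omega,0\bigr)\,,\qquad
\widehat R(t)^2=\bigl(R_T^2-2(n-1)\Lambda(t-T)\bigr)_+\,.
$$
That is, the core moves with $\Lambda$ times its mean curvature until it shrinks to a point, and then stays there.
\end{teo}

In the second class the core is arbitrary.

\begin{teo}\label{main2}
Let $\psi:\Sigma\times[0,S)\to\R^N$ be any smooth mean curvature flow of a closed immersed manifold of dimension $d\geq1$. Let $p\geq1$ and $n=d+p$, and assume that $k\geq2p+2$, which is automatic if $p=1$. Let $r_0>0$ satisfy $T=r_0^2/2p<S$, and let $\varphi^\eps$ start from
$$
\varphi_0:M=\Sigma\times S^p\to\R^N\times\R^{p+1}\,,\qquad\varphi_0(y,\omega)=\bigl(\psi(y,0),r_0\omega\bigr)\,,
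$$
whose mean curvature flow first becomes singular at time $T$. Set $\widehat\tau(t)=t+\frac{p}{q-p}(t-T)_+$. If $\widehat\tau(t_*)<S$, then, as $\eps\to0$,
$$
\varphi^\eps(y,\omega,t)\to\Bigl(\psi\bigl(y,\widehat\tau(t)\bigr),\sqrt{(r_0^2-2pt)_+}\,\omega\Bigr)\qquad\text{uniformly on $M\times[0,t_*]$.}
$$
That is, after time $T$ the core moves with $q/(q-p)$ times its mean curvature.
\end{teo}

\begin{es}
For surfaces the lowest admissible order is $k=4$. On the product of two circles of radii $R>r$ in $\R^4$ we have $|A^4|^2=33(R^{-4}+r^{-4})$, and the flow reduces to
$$
r\dot r=-1+99\eps r^{-4}-33\eps R^{-4}\,,\qquad R\dot R=-1-33\eps r^{-4}+99\eps R^{-4}\,.
$$
The small circle stops shrinking when $99\eps r^{-4}\approx1$, and from then on $R\dot R\approx-4/3$. For a thin torus in $\R^3$, Theorem~\ref{main1} gives instead $R\dot R=-8/3$.
\end{es}

Since the topology of $M$ is fixed, it is no surprise that something survives a collapse. One could still hope that what survives is a mean curvature flow of lower dimension, or at least that it obeys a canonical law. Neither is true.

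\begin{cor}\label{maincor}
For every $n\geq2$ and $m\geq1$ there is a closed embedded $n$--dimensional submanifold of $\R^{n+m}$, mean convex if $m=1$, with first singular time $T$, such that $\lim_{\eps\to0}\varphi^\eps$ exists for all times and all $k>[n/2]+2$, and has the following properties.
\begin{enumerate}
\item It enters a shrinking ball of radius $\sqrt{r_1^2-2n(t-T)}$ from which it is disjoint at time $T$.
\item Different values of $k$ give different limits.
\item If $m\geq2$, there is a second initial submanifold whose limit coincides with the first one at time $T$ and differs from it right afterwards.
\end{enumerate}
\end{cor}

Brakke flows and level set flows of dimension at most $n$ never enter a ball as in (1), see~\cite{ambson,brakke}. So De~Giorgi's question has a negative answer after the first singularity, if convergence is meant for the maps, for their images or for their distance functions. By (3), the limit cannot be described by any evolution law for sets or for maps that has the semigroup property.

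The constants have a simple origin. A tube of radius $\rho$ with $p$--dimensional cross section has energy proportional to $\rho^p+c\eps\rho^{p-q}$ per unit volume of its core. It stops shrinking at the minimizing radius $\delta\sim\eps^{1/q}$, where its energy is $q/(q-p)$ times its area. (The same balance fixes the radius of membrane tubes, see~\cite{djp}.) The energy drives the core, while the area resists its motion. In a ring only the normal part of a translation of the profile counts, which halves the resistance.

The work lies in showing that the flows follow this picture. They must be tracked from scale one down to scale $\delta$, where the perturbation is as strong as the area term, and then for a time of order $\delta^{-2}$ in the natural units of that scale. The estimates of~\cite{bmn} degenerate there and no maximum principle is available. We compute the second variation of $\int|A^k|^2$ on circles and cylinders for all $k$, and we deduce energy estimates which are uniform across both regimes.

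Convergence before the first singularity has been extended to curves with fixed endpoints in~\cite{blns1}, and the small loops that survive on plane curves are studied from a static point of view in~\cite{blns2}. We know of no earlier description of the limit after a collapse onto a submanifold of positive dimension. The collapse of thin tori by mean curvature is classical, see for instance~\cite{sonsou}. The splitting of the profile into center, radius and shape in Section~\ref{secrings} is the usual modulation method, compare~\cite{gangsigal}.

We do not settle the problem for general initial data. In our theorems the whole manifold collapses at once, which is a nongeneric behavior, and we do not treat neckpinches. Moreover, the areas tend to zero after time $T$, so our results neither prove nor contradict the convergence of the area measures to a Brakke flow in general.

The paper is organized as follows. Section~\ref{secnot} collects the results that we quote, and Section~\ref{secstab} contains the second variation formulas. Rings are studied in Section~\ref{secrings}, and products with a general core in Sections~\ref{secgen} and~\ref{secest}. The results stated above are proved in Section~\ref{seclim}.

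\section{Notation and Preliminaries}\label{secnot}

We denote by $D^l$ the tensor of the Euclidean derivatives of order $l$, by $\BBB$ the second fundamental form and by $\HHH$ the mean curvature vector. When needed, we write $A^k_\Gamma$ for the tensor $A^k$ of a submanifold $\Gamma$. The constants $c,C>0$ may change from line to line and never depend on $\eps$. The assumption $k>[n/2]+2$ gives
\begin{equation}\label{qbound}
k\geq4\,,\qquad q\geq\max\{4,n+1\}\,.
\end{equation}
The flow $\varphi^\eps$ moves with velocity equal to minus the $L^2(\mu)$--gradient of $\DG$. We use the following three results.

\begin{teo}[\cite{emiman}]\label{thmem}
For $l\geq2$, the tensor $A^l$ at a point of $M$ is a smooth function of the derivatives of $\varphi$ of orders $1,\dots,l-1$ at that point, and $|A^k|^2\geq c|\BBB|^q$. For every $\eps>0$ and every closed initial immersion, the flow $\varphi^\eps$ exists, is unique and is smooth on $M\times[0,+\infty)$.
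\end{teo}

\begin{teo}[\cite{bmn}]\label{thmbmn}
If $\varphi:M\times[0,T)\to\R^{n+m}$ is the smooth mean curvature flow with the same initial datum, then $\varphi^\eps\to\varphi$ smoothly on compact subsets of $M\times[0,T)$.
\end{teo}

\begin{teo}[\cite{topping}]\label{thmtop}
A closed connected $n$--dimensional immersed submanifold of a Euclidean space has diameter at most $C(n)\int_M|\HHH|^{n-1}\,d\mu$.
\end{teo}

A dilation by $\lambda$ multiplies $|A^k|^2$ by $\lambda^{-q}$. Given $1\leq p<q$, we define $a_l>0$ by
$$
\bigl|D^l|z|\bigr|^2=a_l|z|^{2-2l}\,,\qquad z\in\R^{p+1}\setminus\{0\}\,.
$$
The sphere $S^p_\rho$ of radius $\rho$ has $A^M=\rho|z|-\rho^2/2$, hence $|A^k|^2=a_k\rho^{-q}$. We define $\delta$, and for a given radius $\rho$ the numbers $\beta$ and $\xi$, by
\begin{equation}\label{defdelta}
\eps a_k=\frac{p}{q-p}\,\delta^q\,,\qquad\beta=\Bigl(\frac\delta\rho\Bigr)^q\,,\qquad\xi=\eps a_k\rho^{-q}=\frac{p}{q-p}\,\beta\,.
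\end{equation}

\begin{lemma}\label{rotation}
Let $\Gamma$ be a submanifold of the half--space $\{(x,r)\in\R^N\times\R:r>0\}$ and let $M=\{(x,r\omega):(x,r)\in\Gamma,\ \omega\in S^h\}$. Then
$$
|A^k_M|^2=|A^k_\Gamma|^2+r^{-2}P\,,
$$
where $P$ is a polynomial in $1/r$ and in the components of $A^2_\Gamma,\dots,A^{k-1}_\Gamma$.
\end{lemma}
\begin{proof}
We have $A^M(x,z)=A^\Gamma(x,|z|)$. At a point with $z=re_1$, the components of $A^k_M$ in the directions $x$ and $z_1$ are those of $A^k_\Gamma$. By the chain rule, every other component is a linear combination of components of $r^{l-k}D^lA^\Gamma$ with $1\leq l\leq k-1$. For $l=1$ only $\partial_rA^\Gamma$ occurs, and it equals $r$ on $\Gamma$. So all these components are divisible by $1/r$.
\end{proof}

By uniqueness, the flows preserve the symmetries of the initial immersion. In particular, if $M$ is as in the lemma, then it keeps this form, with $\omega$ fixed along the trajectories. The velocity of $\Gamma$ is minus the gradient of
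\begin{equation}\label{reduced}
\int_\Gamma r^h\bigl(1+\eps|A_M^k|^2\bigr)\,d\mu_\Gamma
\end{equation}
with respect to the scalar product of $L^2(r^h\mu_\Gamma)$.

\section{Stability of Circles and Cylinders}\label{secstab}

We start with plane curves, so $p=1$. Consider
$$
\FF(\gamma)=\int_\gamma\Bigl(1+\frac{|A^k|^2}{(q-1)a_k}\Bigr)\,ds\,.
$$
On the circle of radius $r$ it equals $2\pi(r+r^{1-q}/(q-1))$. By symmetry the unit circle is then a critical point, with $\FF=\pi\Lambda$, and the second variation there is a Fourier multiplier. Let $\mu_j$ be its eigenvalue on $\cos j\theta$.

\begin{prop}\label{circle}
For every $k\geq4$ there is $c>0$ such that $\mu_j\geq cj^{2k-2}$ for all $j\geq2$.
\end{prop}
\begin{proof}
Let $\gamma$ be the convex curve with support function $1+u$, where $u=h\sqrt2\cos j\theta$ and $h$ is small. Its length is $2\pi$. Hence, if
$$
\int_\gamma|A^k|^2\,ds=2\pi\bigl(a_k+Q_jh^2+O(h^3)\bigr)\,,
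$$
we have $\mu_j=2Q_j/((q-1)a_k)$.

If $k=4$, the nonzero components of $A^4$ in the frame given by the tangent $\tau$ and the normal $\nu$ are $A^4_{\tau\tau\nu\nu}=2\kappa^2$, $A^4_{\tau\tau\tau\nu}=\kappa_s$ and $A^4_{\tau\tau\tau\tau}=-3\kappa^2$, see~\cite[Sect.~2]{emiman}. So $|A^4|^2=4\kappa_s^2+33\kappa^4$. As $1/\kappa=1+(1-j^2)u$, we get $Q_j=(j^2-1)^2(4j^2+198)$, which settles this case. From now on $k\geq5$.

{\em Step 1: a formula for $Q_j$.} In polar coordinates the signed distance from $\gamma$ is
$$
\max_\phi\bigl(r\cos(\phi-\theta)-1-u(\phi)\bigr)=r-1-u+\frac{u'^2}{2r}+O(h^3)\,.
$$
Therefore, up to terms which are $O(h^3)$ with all their derivatives,
$$
A^\gamma=r-\frac12+(r-1)u-\frac{u^2+u'^2}2+\frac{u'^2}{2r}\,,
$$
and on $\gamma$ we have $r=1+u-u'^2/2$ and $ds=r(1+u'^2/2)\,d\theta$.

Write $(x)_i=x(x-1)\cdots(x-i+1)$. We introduce in $\R^{k+1}$ the vectors and the scalar product
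$$
v_{\alpha,j}(i)=\Bigl(\frac{\alpha+j}2\Bigr)_i\Bigl(\frac{\alpha-j}2\Bigr)_{k-i}\,,\qquad[v,w]=2^k\sum_{i=0}^k\binom ki v(i)w(i)\,.
$$
In complex notation,
\begin{gather*}
|D^kf|^2=2^k\sum_{i=0}^k\binom ki|\partial^i\bar\partial^{k-i}f|^2\,,\\
\partial^i\bar\partial^{k-i}(r^\alpha e^{\sqrt{-1}j\theta})=v_{\alpha,j}(i)\,r^{\alpha-k}e^{\sqrt{-1}(j+k-2i)\theta}\,.
\end{gather*}
Setting $v=v_{1,0}$ and $w=v_{1,j}-v_{0,j}$, we obtain $[v,v]=a_k$ and
$$
\langle D^kr,D^k(r^\alpha u)\rangle=[v,v_{\alpha,j}]\,r^{1+\alpha-2k}u\,.
$$
We expand $|D^kA^\gamma|^2\,ds/d\theta$ on $\gamma$ and average in $\theta$. The coefficient of $h^2$ has four contributions.
\begin{itemize}
\item The square of $D^kr$ gives $(k-1)(q+1+j^2)a_k$.
\item The double product of $D^kr$ and $D^k((r-1)u)$ gives $-2(q+1)[v,w]+2[v,v_{0,j}]$.
\item The square of $D^k((r-1)u)$ gives $[w,w]$.
\item In the double product of $D^kr$ with the quadratic terms of $A^\gamma$, the latter can be replaced by their averages in $\theta$. This gives $j^2[v,v_{-1,0}]$.
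\end{itemize}
With $\widetilde w=w-(q+1)v$, the sum is
\begin{equation}\label{Qj}
Q_j=[\widetilde w,\widetilde w]+2[v,v_{0,j}]+j^2\bigl((k-1)a_k+[v,v_{-1,0}]\bigr)-(q+1)(k-2)a_k\,.
\end{equation}

{\em Step 2: a lower bound.} Let $c_i=|(1/2)_i|$, so that $|v(i)|=c_ic_{k-i}$. Squaring $\sum_ic_ix^i/i!=2-\sqrt{1-x}$ we find $\sum_i\binom kic_ic_{k-i}=4c_k$. Since $c_{i+1}=(i-1/2)c_i$ for $i\geq1$, we have $c_ic_{k-i}\leq c_1c_{k-1}=c_k/(q+1)$ for $1\leq i\leq k-1$. Hence
$$
a_k\leq2^kc_k^2\Bigl(2+\frac2{q+1}\Bigr)\,.
$$
Next, $v_{-1,0}(i)=(1-2i)(1-2k+2i)v(i)$, so $[v,v_{-1,0}]\geq(1-2k)a_k$. Finally, set
$$
Y_j=\frac1{c_k}\prod_{i=0}^{k-1}\Bigl(\frac j2+i\Bigr)\,.
$$
Then $|v_{0,j}(i)|\leq c_kY_j$ for every $i$, which gives $|[v,v_{0,j}]|\leq2^k\cdot4c_k^2Y_j$. Moreover $|\widetilde w(0)|=c_k|Y_j-Y_{j-1}-q-1|$. We keep only this component of $\widetilde w$ in~\eqref{Qj} and we write $K=k-1\geq4$, so that $q+1=2K-1$. We get
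\begin{equation}\label{Qlow}
\frac{Q_j}{2^kc_k^2}\geq(Y_j-Y_{j-1}-2K+1)^2-8Y_j-\frac{4K(K+1)}{2K-1}j^2-4K(K-1)\,.
\end{equation}
The right hand side is a polynomial in $j$ of degree $2k-2$ with positive leading coefficient. So it remains to show that it is positive for all $j\geq2$.

{\em Step 3: positivity.} For $j\geq2$ we have
$$
\frac{Y_j}{Y_{j-1}}\geq\frac j{j-1}\prod_{i=1}^4\Bigl(1+\frac1{j-1+2i}\Bigr)\geq\Bigl(\frac j{j-1}\Bigr)^2\,.
$$
Indeed, the product is $128/63$ for $j=2$, and it is at least $1+4/(j+4)\geq j/(j-1)$ for $j\geq3$. Thus $y=Y_j/j^2$ satisfies $y\geq Y_2/4$ and $Y_j-Y_{j-1}\geq(2j-1)y\geq\frac32jy$. The number $Y_2/K=k!/(Kc_k)$ increases with $k$ and equals $64/7$ for $k=5$, so $y\geq16K/7$. Using $j\geq2$ and $4(K+1)/(2K-1)\leq20/7$, the right hand side of~\eqref{Qlow}, divided by $j^2$, is at least
$$
\Bigl(\frac32y-K+\frac12\Bigr)^2-8y-K^2-\frac{13}7K\,.
$$
This expression increases with $y$ for $y\geq16K/7$. At $y=16K/7$ it equals $\frac{240}{49}K^2-\frac{124}7K+\frac14$, which is positive for $K\geq4$.
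\end{proof}

We turn to a general $p$. We consider manifolds obtained from $\Gamma\subset\R^N\times(0,+\infty)$ as in Lemma~\ref{rotation} with $h=p$, and we denote by $\VVV(\Gamma)$ the velocity of $\Gamma$.

\begin{lemma}\label{product}
If $\Gamma=(\psi,\rho)$ with $\rho$ constant, then
$$
\VVV(\Gamma)=\Bigl((1+\xi)\HHH_\psi\,,\,-\frac{p(1-\beta)}\rho\Bigr)-\eps\Bigl(\mathrm W_\psi\,,\,\frac p\rho|A^k_\psi|^2\Bigr)\,,
$$
where $\mathrm W_\psi$ is the $L^2$--gradient of $\int|A^k_\psi|^2\,d\mu_\psi$.
\end{lemma}
\begin{proof}
Here $A^M(x,z)=A^\psi(x)+\rho|z|-\rho^2/2$, so the functional~\eqref{reduced} equals
\begin{equation}\label{prodenergy}
\int_\Sigma\rho^p\bigl(1+\eps a_k\rho^{-q}+\eps|A^k_\psi|^2\bigr)\,d\mu_\psi\,.
\end{equation}
Varying $\psi$ gives the first component. Now vary $\rho$ by a function $u$ on $\Sigma$. The first variation of $A^M$ is $(|z|-\rho)u(\pi(x))$, where $\pi$ is the projection onto $\psi(\Sigma)$. The tensor $D^kA^M$ has only pure $x$ and pure $z$ components. On $M$, the pure $x$ derivatives of the variation vanish, and its pure $z$ derivatives are $uD^k|z|$. Hence no derivative of $u$ appears in the first variation of the integrand, which can be computed from~\eqref{prodenergy} as if $u$ were constant.
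\end{proof}

\begin{prop}\label{cylinder}
Write $\Gamma$ as a graph $x\mapsto(x,w(x),\rho+u(x))$ over $\R^d$. The linearization at $Z=(w,u)=0$ of the vertical velocity of the graph is $LZ=(L_1w,L_2u)$, where
\begin{align*}
L_1&=(1+\xi)\Delta-2k\eps(-\Delta)^{k-1}\,,\\
L_2&=\frac{p(1-(q+1)\beta)}{\rho^2}+(1-3\xi)\Delta-2\xi\sum_{j=1}^{k-1}\binom kj\frac{a_{k-j}}{a_k}\rho^{2j-2}(-\Delta)^j\,.
\end{align*}
\end{prop}
\begin{proof}
The symmetry $w\mapsto-w$ excludes mixed terms. If $u=0$ and $x'$ denotes the coordinates of $\R^N$ normal to $\R^d$, then $A^\psi=|x|^2/2+\langle x',w(x)\rangle+O(w^2)$. So $|A^k_\psi|^2=k|D^{k-1}w|^2+O(w^3)$, and Lemma~\ref{product} gives $L_1$.

If $w=0$, we can drop the variables $x'$. The squared distance is $(b-u)^2-b^2|Du|^2+O(u^3)$, where $b=|z|-\rho$. Thus
$$
A^M=\frac{|x|^2-\rho^2}2+\rho|z|+bu-\frac{u^2}2+\frac{b^2}2|Du|^2+O(u^3)\,.
$$
Since $D^k|z|^2=0$, on $M$ we get
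\begin{align*}
D_z^kA^M&=(\rho+u-\rho|Du|^2)D^k|z|+O(u^3)\,,\\
D_x^jD_z^{k-j}A^M&=D^ju\otimes D^{k-j}|z|+O(u^2)\qquad\text{for $1\leq j\leq k-1$,}
\end{align*}
and $D_x^kA^M=O(u^2)$. Consequently
$$
|A^k|^2=a_k(\rho+u)^{-q}(1-2|Du|^2)+\sum_{j=1}^{k-1}\binom kja_{k-j}\rho^{2-2(k-j)}|D^ju|^2+O(u^3)\,.
$$
With $e(r)=r^p+\eps a_kr^{p-q}$, the integrand of~\eqref{reduced} with respect to $dx$ is then
$$
e(\rho+u)+\rho^p\Bigl(\frac{1-3\xi}2|Du|^2+\xi\sum_{j=1}^{k-1}\binom kj\frac{a_{k-j}}{a_k}\rho^{2j-2}|D^ju|^2\Bigr)+O(u^3)\,.
$$
The vertical velocity is the Euler--Lagrange expression multiplied by $-(\rho+u)^{-p}\sqrt{1+|Du|^2}$. As $r^{-p}e'(r)=p(1-(\delta/r)^q)/r$, its linearization is $L_2$.
\end{proof}

\section{Evolving Rings}\label{secrings}

In this section $p=1$, and we allow $\eps=0$, that is, the mean curvature flow. We set $\nu(\theta)=(\cos\theta,\sin\theta)$ and $s=2k-1$, and we denote by $\Vert\cdot\Vert_l$ the norm of $H^l(S^1)$ defined through Fourier series.

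The flow of a ring keeps the form~\eqref{ring}. Suppose that its profile is, up to reparametrization,
\begin{equation}\label{polar}
(R,0)+\rho\bigl(1+u(\theta)\bigr)\nu(\theta)\,,\qquad\text{$u$ even,}\quad\int_{S^1}u=\int_{S^1}u\cos\theta=0\,.
\end{equation}
By the implicit function theorem, every profile which is $C^1$--close to a circle, relative to its size, has a unique such representation with $u$ small, and $R$, $\rho$, $u$ depend smoothly on time. We set
$$
\sigma=\rho/R\,,\qquad\zeta=\sigma+\Vert u\Vert_s\,,
$$
and we define $\beta$ by~\eqref{defdelta}.

\begin{prop}\label{modulation}
There are $\zeta_0,c,C>0$ and $\beta_1\in(1,2]$, depending only on $n$ and $k$, such that, whenever $\zeta\leq\zeta_0$ and $\beta\leq\beta_1$,
\begin{gather}
|\rho\dot\rho+1-\beta|+\bigl|\rho\dot R+(n-1)(1-\beta+\Lambda\beta)\sigma\bigr|\leq C\zeta^2\,,\label{odes}\\
\frac d{dt}\log\frac{\Vert u\Vert_s}\sigma\leq-\frac c{\rho^2}\qquad\text{if $\Vert u\Vert_s\geq\sigma/2$.}\label{decay}
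\end{gather}
\end{prop}
\begin{proof}
We translate and dilate the profile to $\widetilde\gamma=(1+u)\nu$. By Lemma~\ref{rotation}, the functional~\eqref{reduced} becomes a constant multiple of
$$
(1-\beta)\int_{\widetilde\gamma}(1+\sigma\widetilde\gamma_1)^{n-1}\,ds+\beta\int_{\widetilde\gamma}(1+\sigma\widetilde\gamma_1)^{n-1}\Bigl(1+\frac{|A^k_{\widetilde\gamma}|^2+\sigma^2\widetilde P}{(q-1)a_k}\Bigr)\,ds\,,
$$
where $\widetilde P$ depends smoothly on $\sigma$, on $\widetilde\gamma$ and on its derivatives of order less than $k$. So the outer normal velocity $V$ of the profile satisfies
$$
\rho V=-(1-\beta)U_1-\beta U_2\,,
$$
where $U_1$ and $U_2$ are the gradients of the two integrals with respect to the measure $(1+\sigma\widetilde\gamma_1)^{n-1}ds$. They are smooth functions of $\theta$, $\sigma$, $u$ and the derivatives of $u$ up to the orders $2$ and $2k-2$ respectively.

To first order in $(\sigma,u)$ we have $U_1=1-u-u''+(n-1)\sigma\cos\theta$. The second integral is $\FF+(n-1)\sigma\FF_{e_1}+O(\sigma^2)$, where $\FF_v$ is obtained by inserting the weight $\langle\widetilde\gamma,v\rangle$ in $\FF$. The gradient of $\FF_v$ at the unit circle is linear in $v$ and equivariant under $O(2)$, so it equals $\lambda\langle v,\nu\rangle$ for some $\lambda$. Translating the circle in the direction $e_1$ we find $\pi\lambda=\FF(S^1)$, that is, $\lambda=\Lambda$. Since the circle is critical for $\FF$, to first order $U_2$ is the second variation operator of $\FF$ applied to $u$, plus $(n-1)\Lambda\sigma\cos\theta$.

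Let $a=\rho\dot\rho$ and $b=\rho\dot R$. We differentiate~\eqref{polar} in time and take the normal component, obtaining
\begin{multline}\label{equ}
\rho^2u_t+a(1+u)+b\Bigl(\cos\theta+\frac{u'\sin\theta}{1+u}\Bigr)=\rho V\sqrt{1+\frac{u'^2}{(1+u)^2}}\\
=-(1-\beta)-(n-1)(1-\beta+\Lambda\beta)\sigma\cos\theta-\mathcal Lu+(1-\beta)\NN_1+\beta\NN_2\,.
\end{multline}
Here $\mathcal L$ is the Fourier multiplier with eigenvalues $(1-\beta)(j^2-1)+\beta\mu_j$. The terms $\NN_1$ and $\NN_2$ are smooth functions of the same arguments as $U_1$ and $U_2$, and they vanish to second order at $(\sigma,u)=0$. As $\Vert u\Vert_{C^{2k-2}}\leq C\zeta$, they are pointwise $O(\zeta^2)$, and Moser's estimates (see~\cite[Ch.~13, Sect.~3]{taylor}) give
$$
\Vert\NN_1\Vert_{s-1}\leq C\zeta(\sigma+\Vert u\Vert_{s+1})\,,\qquad\Vert\NN_2\Vert_{s-k+1}\leq C\zeta(\sigma+\Vert u\Vert_{s+k-1})\,.
$$
The functions $u$, $u_t$ and $\mathcal Lu$ are orthogonal to $1$ and $\cos\theta$. Projecting~\eqref{equ} on $\cos\theta$ we first get $|b|\leq C\zeta$, and then the projections on $1$ and $\cos\theta$ give~\eqref{odes}.

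By Proposition~\ref{circle} there is $\beta_1\in(1,2]$ such that
$$
(1-\beta)(j^2-3)+\beta\mu_j\geq c(j^2+\beta j^{2k-2})\qquad\text{for $j\geq2$ and $0\leq\beta\leq\beta_1$.}
$$
The numbers on the left are the eigenvalues of $\mathcal L-2(1-\beta)$. Set $\DD^2=\Vert u\Vert^2_{s+1}+\beta\Vert u\Vert^2_{s+k-1}$. We take the scalar product of~\eqref{equ} with $u$ in $H^s$ and we use $\rho^2\dot\sigma/\sigma=a-\sigma b$. Since $2a-\sigma b=-2(1-\beta)+O(\zeta^2)$, we obtain
\begin{align*}
\rho^2\Vert u\Vert_s^2\,\frac d{dt}\log\frac{\Vert u\Vert_s}\sigma&\leq-\langle u,(\mathcal L+2a-\sigma b)u\rangle_s+C\zeta\DD(\sigma+\DD)\\
&\leq-c\DD^2+C\zeta\DD(\sigma+\DD)\,.
\end{align*}
If $\Vert u\Vert_s\geq\sigma/2$, then $\sigma\leq2\DD$, and~\eqref{decay} follows for $\zeta_0$ small.
\end{proof}

\begin{cor}\label{thin}
There is $\sigma_*>0$ with the following property. Suppose that $\Vert u\Vert_s\leq\sigma<\sigma_*$ and $\beta\leq1$ at some time $t_0$. Until $\sigma$ reaches $\sigma_*$ (or, if $\eps=0$, until $\rho$ reaches zero) the representation~\eqref{polar} holds with $\Vert u\Vert_s\leq\sigma$ and $\beta\leq\beta_1$, and
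\begin{gather}
\frac d{dt}\rho^2\leq-1\quad\text{if $\rho\geq2\delta$,}\qquad\qquad-C\leq\frac d{dt}R^2\leq-1\,,\label{crude}\\
\Bigl|\frac d{dt}\bigl(R^2+(n-1)(\Lambda-1)\rho^2\bigr)+2(n-1)\Lambda\Bigr|\leq C\sigma\,.\label{sharp}
\end{gather}
\end{cor}
\begin{proof}
Take $3\sigma_*\leq\zeta_0$. The inequality $\Vert u\Vert_s\leq\sigma$ is preserved by~\eqref{decay}. Then $\zeta\leq2\sigma$, and~\eqref{odes} reads
$$
\frac d{dt}\rho^2=-2(1-\beta)+O(\sigma^2)\,,\qquad\frac d{dt}R^2=-2(n-1)(1-\beta+\Lambda\beta)+O(\sigma)\,.
$$
If $\sigma_*$ is small, then $\dot\rho>0$ when $\beta=\beta_1$, so $\beta$ cannot exceed $\beta_1$. These equations also give~\eqref{crude}, and eliminating $\beta$ we get~\eqref{sharp}. The bounds keep the profile close to a circle, so the representation persists. If $\eps=0$, they also bound the curvature as long as $\rho$ stays away from zero, so the flow does not stop earlier.
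\end{proof}

\begin{lemma}\label{examples}
If $r_0/R_0$ is small, the ring with profile $(R_0,0)+r_0\nu$ is mean convex and collapsing.
\end{lemma}
\begin{proof}
Its mean curvature is $1/r_0+(n-1)\cos\theta/(R_0+r_0\cos\theta)>0$. By Corollary~\ref{thin} with $\eps=0$ (and any fixed $k$), we have $\rho^2\leq r_0^2-t$ and $R^2\geq R_0^2-Cr_0^2$. So $\sigma$ stays below $\sigma_*$, and the flow exists until a time $T$ at which $\rho\to0$, $R\to R_T>0$ and $\Vert u\Vert_s\leq\sigma\to0$. By~\eqref{odes}, $\rho^2$ is comparable with $T-t$, and $|\BBB|\leq C/\rho$. The interior estimates of~\cite{eckhui} then bound all the derivatives of $u$, and $u\to0$ smoothly by interpolation.
\end{proof}

\section{The Case of a General Core}\label{secgen}

In this section and in the next one we work under the hypotheses of Theorem~\ref{main2}, on the interval $[0,t_*]$ and with $\eps$ small. The constants may depend on $k$, $p$, $r_0$, $\psi$ and $t_*$.

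We compare $\varphi^\eps$ with the product that solves the equation of Lemma~\ref{product} without its last term. Define $\rho(t)$ and $\tau(t)$ by
\begin{equation}\label{reference}
\rho\dot\rho=-p(1-\beta)\,,\quad\rho(0)=r_0\,,\qquad\dot\tau=1+\xi\,,\quad\tau(0)=0\,.
\end{equation}
Then $\rho$ decreases and $\rho>\delta$. Since $k\geq2p+2$ means $q\geq4p$, we have
\begin{equation}\label{third}
0<\beta<1\,,\qquad0<\xi<\frac p{q-p}\leq\frac13\,.
\end{equation}

\begin{lemma}\label{odelemma}
We have $0\leq\rho^2-(r_0^2-2pt)_+\leq C\delta^2$ and $|\tau-\widehat\tau|\leq C\delta^2$.
\end{lemma}
\begin{proof}
By~\eqref{reference}, $\rho^2-(r_0^2-2pt)=2p\int_0^t\beta\geq0$. As long as $\rho\geq2\delta$, this integral is at most $C\delta^q\int_{2\delta}^\infty r^{1-q}\,dr\leq C\delta^2$. When $\rho\leq2\delta$ the first claim is obvious. The second one follows, since
$$
\tau=t+\frac p{q-p}\int_0^t\beta=t+\frac p{q-p}\Bigl(t-T+\frac{\rho^2}{2p}\Bigr)\,.\qedhere
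$$
\end{proof}

In particular, $\tau$ stays in a compact subinterval of $[0,S)$. So the immersions $\bar\psi=\psi(\cdot,\tau(t))$ form a compact family in $C^\infty$, and $\partial_t\bar\psi=(1+\xi)\HHH_{\bar\psi}$ is bounded with all its space derivatives. Set $\bar\Gamma=(\bar\psi,\rho):\Sigma\to\R^N\times\R$. We denote by $\nabla$, $\nabla_t$ and $\Delta=-\nabla^*\nabla$ the covariant derivatives and the Laplacian of the normal bundle of $\bar\Gamma$.

By symmetry, $\varphi^\eps=(\Psi,r\omega)$, where $\Gamma=(\Psi,r)$ is an immersion of $\Sigma$ with $\partial_t\Gamma=\VVV(\Gamma)$. As long as $\Gamma$ is a $C^1$--small normal graph over $\bar\Gamma$, we write
\begin{equation}\label{graph}
\Gamma(\cdot,t)=(\bar\Gamma+Z)(\cdot,t)\circ\Phi_t\,,\qquad Z=(w,u)\,.
\end{equation}
Here $w$ is normal to $\bar\psi$, $u$ is a function and $\Phi_t$ is a diffeomorphism of $\Sigma$. At time zero $Z=0$ and $\Phi_0$ is the identity. We collect the rescaled derivatives of $Z$ in
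$$
Y=\bigl(w,\ u/\rho,\ \nabla Z,\ \delta\nabla^2Z,\ \dots,\ \delta^{2k-3}\nabla^{2k-2}Z\bigr)\,.
$$

\begin{lemma}\label{equation}
There is $c_0>0$ such that, as long as $|Y|\leq c_0$,
\begin{equation}\label{eqZ}
\nabla_tZ=LZ+f+\RR_1+\delta^{-1}\RR_2\,,\qquad f=-\eps\Bigl(\mathrm W_{\bar\psi}\,,\,\frac p\rho|A^k_{\bar\psi}|^2\Bigr)\,.
\end{equation}
Here $L$ is given by the formulas of Proposition~\ref{cylinder}, with the Laplacian of the normal bundle. The term $\RR_i$ is a function of $(y,t,Y)$ which vanishes to order $i$ at $Y=0$, and whose derivatives of any order in $y$ and $Y$ are bounded uniformly in $t$ and $\eps$.
\end{lemma}
\begin{proof}
We first claim that, in local coordinates on $\Sigma$,
\begin{equation}\label{structure}
\VVV(\Gamma)=\delta^{-1}\mathcal V\bigl(\delta/r,\partial\Gamma,\delta\partial^2\Gamma,\dots,\delta^{2k-3}\partial^{2k-2}\Gamma\bigr)\,,
\end{equation}
where $\mathcal V$ is smooth, polynomial in its first argument, and independent of $\eps$. Let $\delta=1$. By Lemma~\ref{rotation}, the integrand of~\eqref{reduced} is $r^p$ times a polynomial in $1/r$, whose coefficients are smooth functions of $\partial\Gamma,\dots,\partial^{k-1}\Gamma$. So its Euler--Lagrange expression, divided by $r^p$, has the stated form. The general case follows by applying this to $\delta^{-1}\Gamma(\delta\,\cdot)$.

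Let $\Pi$ be the projection onto the normal space of $\bar\Gamma$ along the tangent space of $\bar\Gamma+Z$. Differentiating~\eqref{graph} in time we get
\begin{equation}\label{projected}
\nabla_tZ=\Pi\VVV(\bar\Gamma+Z)-\partial_t\bar\Gamma-\Pi(\partial_tZ)^\top\,,
\end{equation}
where $\top$ denotes the part tangent to $\bar\Gamma$. The vector $(\partial_tZ)^\top$ is linear in $w$ with bounded coefficients, so the last term can be included in $\RR_1$.

We now regard $\vartheta=\delta/\rho\in[0,1]$ and $\delta\geq0$ as independent variables. We have $\delta/r=\vartheta/(1+u/\rho)$, and the other arguments in~\eqref{structure} are smooth functions of $(y,\tau,\delta,Y)$. Thus
$$
\Pi\VVV(\bar\Gamma+Z)=\delta^{-1}G(y,\tau,\vartheta,\delta,Y)
$$
with $G$ smooth. For $j\geq2$, the quantities $\delta^{j-1}\partial^j(\bar\Gamma+Z)$ and $\delta^{j-1}\nabla^jZ$ differ by terms that carry a factor $\delta$. So at $\delta=0$ the only remaining effect of the curvature of $\bar\psi$ is the tangential term, linear in $w$, in $\partial(\bar\Gamma+Z)$. If $w$ is the only nonzero entry of $Y$, this term just reparametrizes a flat plane, and $G$ does not change. If instead the entry $w$ vanishes, $\delta^{-1}G$ is the vertical velocity of a graph over a flat plane. Hence the differential of $G$ in $Y$ at $(\delta,Y)=0$ is the linear expression $\delta LZ$ of Proposition~\ref{cylinder}. Taylor's formula in $(\delta,Y)$ gives
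$$
G=G|_{Y=0}+\delta LZ+\delta\RR_1+\RR_2\,.
$$
Reordering the covariant derivatives in $LZ$ produces terms of lower order, which only change $\RR_1$, and the local expressions are patched with a partition of unity. Finally, $\delta^{-1}G|_{Y=0}-\partial_t\bar\Gamma=\VVV(\bar\Gamma)-\partial_t\bar\Gamma=f$, by Lemma~\ref{product} and~\eqref{reference}.
\end{proof}

\section{$\eps$--Independent Estimates}\label{secest}

For sections of the normal bundle of $\bar\Gamma$, and similarly for tensors, we use the scalar products
$$
\langle Z,Z'\rangle_l=\int_\Sigma\bigl\langle Z,(1-\delta^2\Delta)^lZ'\bigr\rangle\,d\mu_{\bar\psi}\,.
$$
By elliptic estimates, $\Vert Z\Vert_l$ is uniformly equivalent to $\sum_{j\leq l}\delta^j\Vert\nabla^jZ\Vert_{L^2}$. Up to the factor $\delta^{d/2}$, these are the Sobolev norms of the metric of $\bar\psi/\delta$, whose geometry is uniformly bounded. So the Sobolev and Moser inequalities hold with uniform constants. We fix an integer $s>2k-2+d/2$.

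\begin{prop}\label{estimate}
For $\eps$ small, the representation~\eqref{graph} holds on $[0,t_*]$, and
$$
\Vert Z\Vert_s\leq C\eps\rho^{-5/4}\,,\qquad\Vert Y\Vert_{L^\infty}\leq C\delta^{3/4}\,.
$$
\end{prop}
\begin{proof}
Set
$$
\eta=\delta^{-1-d/2}\Vert Z\Vert_s\,,\qquad\DD^2=\rho^{-2}\Vert u\Vert_s^2+\langle Z,-\Delta Z\rangle_{s+k-2}\,.
$$
From the definitions, the inequality $\rho>\delta$ and the Sobolev embedding we get
\begin{gather}
\Vert Y\Vert_{s-k+1}\leq C(\Vert Z\Vert_s+\DD)\,,\qquad\Vert Z\Vert_{s+k-1}\leq C(\Vert Z\Vert_s+\delta\DD)\,,\label{norms}\\
\Vert Y\Vert_{L^\infty}\leq C\eta\,,\qquad\Vert Y\Vert_{L^\infty}\leq C\delta^{-d/2}(\Vert Z\Vert_s+\DD)\,.\label{sups}
\end{gather}
We work on the maximal time interval on which~\eqref{graph} holds and $\eta\leq\eta_0$, where $\eta_0>0$ is a small constant to be chosen. On this interval Lemma~\ref{equation} applies. The commutator $[\nabla_t,\Delta]$ is an operator of second order with bounded coefficients, hence
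$$
\frac12\frac d{dt}\Vert Z\Vert_s^2\leq\langle Z,\nabla_tZ\rangle_s+C\Vert Z\Vert_s^2\,.
$$
We estimate the four terms of~\eqref{eqZ}.

The operator $L$ is a polynomial in $\Delta$. By~\eqref{third}, the coefficients of $(-\Delta)^j$ in $-L_1$ and $-L_2$ are nonnegative for all $j\geq1$. For $j=1$ they are $1+\xi$ and $1-3\xi+2k\xi a_{k-1}/a_k$, which are bounded below by a positive constant. For $j=k-1$ both equal $2k\eps$, a constant multiple of $\delta^{2k-4}$. Therefore
$$
\langle Z,LZ\rangle_s\leq\frac{p(1-(q+1)\beta)}{\rho^2}\Vert u\Vert_s^2-c_1\langle Z,-\Delta Z\rangle_{s+k-2}
$$
for some $c_1>0$. Clearly $\langle Z,f\rangle_s\leq C\eps\rho^{-1}\Vert Z\Vert_s$.

For the remainders we use $\langle Z,\RR_i\rangle_s\leq\Vert Z\Vert_{s+k-1}\Vert\RR_i\Vert_{s-k+1}$ and Moser's estimates
$$
\Vert\RR_1\Vert_l\leq C\Vert Y\Vert_l\,,\qquad\Vert\RR_2\Vert_l\leq C\Vert Y\Vert_{L^\infty}\Vert Y\Vert_l\,.
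$$
By~\eqref{norms},
\begin{align*}
\langle Z,\RR_1\rangle_s&\leq C(\Vert Z\Vert_s+\delta\DD)(\Vert Z\Vert_s+\DD)\,,\\
\delta^{-1}\langle Z,\RR_2\rangle_s&\leq C(\delta^{-1}\Vert Z\Vert_s+\DD)\Vert Y\Vert_{L^\infty}(\Vert Z\Vert_s+\DD)\leq C\eta(\Vert Z\Vert_s+\DD)^2\,.
\end{align*}
In the last step we used the second inequality of~\eqref{sups} for the term $\delta^{-1}\Vert Z\Vert_s$, and the first one for the term $\DD$. If $\eta_0$ and $\delta$ are small, the sum of these two contributions is at most $\min\{c_1,p/4\}\DD^2+C\Vert Z\Vert_s^2$.

By~\eqref{reference} we have
$$
\frac{p(1-(q+1)\beta)+p/4}{\rho^2}\leq\frac54\,\frac{p(1-\beta)}{\rho^2}=-\frac54\,\frac{\dot\rho}\rho\,,
$$
and the right hand side is nonnegative. Adding up,
$$
\frac12\frac d{dt}\Vert Z\Vert_s^2\leq\Bigl(C-\frac54\,\frac{\dot\rho}\rho\Bigr)\Vert Z\Vert_s^2+C\frac\eps\rho\Vert Z\Vert_s\,.
$$
Since $Z=0$ at time zero, Gronwall's lemma gives $\rho^{5/4}\Vert Z\Vert_s\leq C\eps$. By~\eqref{qbound} we have $q\geq\max\{4,d+2\}$, hence $q-d/2\geq3$, and
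$$
\eta\leq C\delta^{q-9/4-d/2}\leq C\delta^{3/4}\,.
$$
For $\eps$ small this is less than $\eta_0$. As the flow is smooth for all times, the maximal interval is the whole of $[0,t_*]$.
\end{proof}

\section{Convergence after the First Singularity}\label{seclim}

\begin{proof}[Proof of Theorem~\ref{main1}]
We first look at the mean curvature flow. By hypothesis, for $t$ close to $T$ its profile has the form~\eqref{polar}, with $\rho\to0$, $\zeta\to0$ and $R\to R_T$. By~\eqref{odes} we have $\rho^2\leq C(T-t)$, so $\rho^{-2}$ is not integrable near $T$. Then~\eqref{decay} shows that $\Vert u\Vert_s<\sigma$ for all $t$ close to $T$.

Fix such a time $t_0$. From now on $R$, $\rho$ and $u$ refer to $\varphi^\eps$, and $o(1)$ denotes a quantity which tends to zero when first $\eps\to0$ and then $t_0\to T$. By Theorem~\ref{thmbmn}, $\varphi^\eps\to\varphi$ smoothly on $M\times[0,t_0]$. So at time $t_0$ the hypotheses of Corollary~\ref{thin} hold for $\eps$ small, with
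$$
\rho_0=\rho(t_0)=o(1)\,,\qquad R(t_0)=R_T+o(1)\,.
$$
By~\eqref{crude} there is a first time $t_1<+\infty$ at which $\sigma=\sigma_*$, and on $[t_0,t_1]$
$$
\delta^2/4\leq\rho^2\leq\max\{\rho_0^2-(t-t_0),4\delta^2\}\,.
$$
For $t\leq t_0+\rho_0^2$ we have $R=R_T+o(1)$, hence $\sigma=o(1)$. Therefore $t_1>t_0+\rho_0^2$, and
\begin{equation}\label{end}
\delta/2\leq\rho(t_1)\leq2\delta\,,\qquad R(t_1)=\rho(t_1)/\sigma_*\leq C\delta\,.
\end{equation}
Again by~\eqref{crude} we have $1/R\leq-2\dot R$, so $\int_{t_0}^{t_1}\sigma\,dt\leq2\rho_0R(t_0)=o(1)$. Integrating~\eqref{sharp} we find
$$
R(t)^2=R_T^2-2(n-1)\Lambda(t-T)+o(1)\qquad\text{uniformly on $[t_0,t_1]$.}
$$
The point $\varphi^\eps(\omega,\theta,t)$ lies within distance $2\rho$ of $(R(t)\omega,0)$. So $\varphi^\eps$ differs from the claimed limit by $o(1)$ on $M\times[t_0,t_1]$. Moreover, by~\eqref{end}, $t_1$ differs by $o(1)$ from the time at which $\widehat R$ vanishes.

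It remains to consider $t\geq t_1$. By~\eqref{end} and the bound $\Vert u\Vert_s\leq\sigma_*$, we have $\DG\leq C\delta^n$ at time $t_1$, hence at all later times. Since $n-1\leq q$, Theorem~\ref{thmem} gives
$$
|\delta\HHH|^{n-1}\leq1+|\delta\HHH|^q\leq C(1+\eps|A^k|^2)\,.
$$
By Theorem~\ref{thmtop}, the diameter of $\varphi^\eps(M,t)$ is at most $C\delta^{1-n}\DG\leq C\delta$. This set is symmetric with respect to the origin, so $|\varphi^\eps|\leq C\delta$ on $M\times[t_1,+\infty)$. Letting $\eps\to0$ and then $t_0\to T$ concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
By Lemma~\ref{odelemma} and Proposition~\ref{estimate}, $\bar\Gamma+Z$ converges uniformly to $\bigl(\psi(\cdot,\widehat\tau),\sqrt{(r_0^2-2pt)_+}\bigr)$. So we only have to show that the diffeomorphisms $\Phi_t$ in~\eqref{graph} tend to the identity.

Let $X=\partial_t\Phi_t\circ\Phi_t^{-1}$. Then
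$$
d(\bar\Gamma+Z)(X)=\VVV(\bar\Gamma+Z)-(\partial_t\bar\Gamma+\nabla_tZ)-(\partial_tZ)^\top\,.
$$
On the right, the first term is normal to $\bar\Gamma+Z$, the second one is normal to $\bar\Gamma$, and the third one is $O(|w|)$. Taking the components tangent to $\bar\Gamma+Z$ we get
$$
|X|\leq C|\nabla Z|\bigl(1+|\dot\rho|+|\nabla_tZ|\bigr)+C|w|\,.
$$
By~\eqref{eqZ} and Proposition~\ref{estimate}, $|\nabla_tZ|\leq C\delta^{-1}|Y|+C\eps/\rho\leq C\delta^{-1/4}$. Since $\int|\dot\rho|\,dt\leq r_0$, we conclude that $\int_0^{t_*}\Vert X\Vert_{L^\infty}\,dt\leq C\delta^{1/2}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{maincor}]
Take a ring given by Lemma~\ref{examples}, in $\R^{n+1}\subset\R^{n+m}$. By symmetry $\varphi^\eps$ stays in $\R^{n+1}$, and $A^M$ does not depend on the additional variables. So Theorem~\ref{main1} applies, for every admissible $k$.

We have $2(n-1)\Lambda>4(n-1)\geq2n$. Hence, if $r_1<R_T$ is close to $R_T$, the function $\widehat R(t)^2$ falls below $r_1^2-2n(t-T)$ while the latter is still positive. This proves (1), with the ball centered at the origin. Claim (2) holds because $\Lambda$ is strictly decreasing in $k$.

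For (3) we apply Theorem~\ref{main2} with $p=1$ and $r_0^2=2T$, and with $\psi$ the flow of the round sphere in $\R^n$ whose radius at time $T$ is $R_T$. At time $T$ both limits are the map $(\omega,\theta)\mapsto(R_T\omega,0)$. Afterwards one core moves with $\Lambda$ times its mean curvature and the other with $\Lambda/2$ times its mean curvature.
\end{proof}

\end{document}
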